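\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{MainThm}[Thm]{Main Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newenvironment{Proof}[1][Proof]{\noindent{\it #1.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\bB}{\overline{B}}
\newcommand{\DA}{\mathbf{DA}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
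\DeclareMathOperator{\Cone}{Cone}
\newcommand{\pol}{\mathit{pol}}

\begin{document}

\title{Bloch groups without vanishing conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Bloch groups in all weights over an arbitrary regular base,
together with an injective Eisenstein symbol from the kernel of their
differential to motivic cohomology. This is done for elliptic curves, for the
multiplicative group, and for abelian schemes of any dimension. In the first
two cases the result was known under vanishing conjectures of
Beilinson--Soul\'e type, and the regulators are the Eisenstein--Kronecker series
and the classical polylogarithms. The symbol extends to a morphism on the whole
polylogarithmic complex. The construction involves choices. It is equivariant
for Galois actions and respects the distribution relations.
\end{abstract}

\setcounter{section}{-1}
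\section{Introduction}

Zagier's conjecture \cite{Z} and its elliptic analogue \cite{W1} describe certain
motivic cohomology groups by generators and relations. Each has a
\emph{weak version}, according to which suitable divisors define motivic classes
with prescribed regulators. The \emph{strong version} adds that all classes arise
in this way. This paper is about the weak version.

Let $\Eh$ be an elliptic curve over a regular base $B$. Put
$V=\Eh(B)\otimes\Q$, and write $\Eh^{(n)}$ for the kernel of the sum
$\Eh^{n+1}\to\Eh$. One asks for the following data:
\begin{itemize}
\item[(a)] \emph{Bloch groups} $\Bl_k$, spanned over $\Q$ by symbols $\{s\}_k$,
where $s$ runs through the nowhere vanishing sections of $\Eh$.
\item[(b)] \emph{Differentials} $\delta:\Bl_k\to V\otimes\Bl_{k-1}$, with
$\delta\{s\}_k=s\otimes\{s\}_{k-1}$.
\item[(c)] For $k\ge2$, injective maps, the \emph{Eisenstein symbols},
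\[
\Eis_k:\ker(\delta\,|\Bl_k)\longrightarrow
H^{k-1}_{\Mh}(\Eh^{(k-2)},\Q(k-1))^{\rm sgn},
\]
whose regulators are given by Eisenstein--Kronecker series.
\end{itemize}
Injectivity gives the problem its content. It forces relations in weight $k$, and
these produce divisors in weight $k+1$ for which a motivic class has to be found.

On torsion divisors, the symbol is due to Beilinson \cite{Be}; see also
\cite{BL}. Goncharov and Levin \cite{GL} settled the case $k=3$ over a field,
including surjectivity. Wildeshaus \cite[2.2.10, 2.3.5]{W2} obtained (a)--(c) for
all $k$ under two hypotheses. One is that distinct sections never meet. The
other, needed for $k\ge4$, is his elliptic analogue of the Beilinson--Soul\'e
vanishing conjecture.

The situation for the multiplicative group is similar. The weak version holds for
number fields, by Borel's theorem and the work of Beilinson--Deligne and de Jeu
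(see \cite{BD}, \cite{J}). For a general field, de Jeu's maps from
polylogarithmic complexes to $K$-theory require the Beilinson--Soul\'e
conjecture, except in low weights and near the top degree. The recent
construction of Kimura \cite{K} still needs vanishing in degree zero.
Unconditional results of a stronger kind are available in the degree next to
Milnor $K$-theory \cite{Bo}, and for multiple polylogarithms over number fields
\cite{KRS}.

Our \emph{first} aim is to construct (a)--(c) for every elliptic curve over every
regular base, with neither hypothesis (Corollary~\ref{ell}). Our \emph{second}
aim is to do the same for the classical polylogarithm over every field
(Corollary~\ref{cl}). In both cases we map the entire polylogarithmic complex to
motivic cohomology. Our \emph{third} aim is to treat abelian schemes of relative
dimension $g$ (Corollary~\ref{ab}). Their polylogarithm lives in degree $2g-1$,
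and for $g\ge2$ no general vanishing of the lower cohomology can be expected.
The three results are cases of Main Theorem~\ref{main}.

Here is the method. The polylogarithm at a section $s$ can be represented by
cochains $\rho_k(s)$ with $d\rho_k(s)=s\cdot\rho_{k-1}(s)$. For the multiplicative
group, such cochains were written down by Bloch and K\v r\'\i\v z \cite{BK}. A
relation in weight $k$ gives a coboundary, and a bounding cochain enters the
construction in weight $k+1$. If one treats one divisor at a time, as in
\cite{K}, then vanishing is needed to reconcile the various bounding cochains.
We choose them for all relations of a given weight at once, linearly, and absorb
the choice into the $\rho_k(s)$. Only then do we define the relations of the next
weight. Nothing is left to reconcile. This step is elementary, and it is close in
spirit to Sullivan's $1$-minimal models, which were applied to cycle complexes in
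\cite{BK}. To make it available, we put the polylogarithm on the level of
cochains, using the Kummer complexes of Huber and Kings \cite{HK}. These also
make the disjointness hypothesis unnecessary.

Let us say what is not proved. We obtain neither surjectivity nor any vanishing
conjecture, and we do not treat integrality. From weight $4$ on in the elliptic
case, and weight $3$ on in the classical case, the relations may depend on our
choices. We therefore do not get the compatibility with arbitrary base change
which holds in \cite{W2} under the vanishing conjecture. We do get Galois
equivariance, and compatibility with pullback to any base on which the relevant
groups vanish (Proposition~\ref{choice}). Finally, we do not claim that our
relations contain all functional equations, as those of \cite{G} do by definition.

Section~\ref{I} constructs the polylogarithms. Section~\ref{II} states the main
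results, and Section~\ref{III} proves them.

\section{The motivic polylogarithm}\label{I}

Subsection~\ref{sheaves} collects the facts on motives that we use. In
Subsection~\ref{twist} we describe logarithmic sheaves as twisted complexes.
Subsection~\ref{polylog} defines the polylogarithm by its residue. This follows
the pattern of \cite{BL}, \cite{Ki} and \cite{HK}. We include proofs, because the
elliptic case requires modified coefficients.

\subsection{Motivic sheaves}\label{sheaves}

Throughout, $B$ is a regular, connected, separated noetherian scheme of finite
dimension. We let $\pi:G\to B$ be either $\Gm$ or an abelian scheme, of relative
dimension $g\ge1$ and with unit section $e$. Put $U=G-e(B)$.

Let $\DA(B)$ be the category of \'etale motives with rational coefficients
\cite{CD}. It is the homotopy category of symmetric Tate spectra of complexes of
\'etale sheaves of $\Q$-vector spaces on smooth $B$-schemes. For an object $K$ and
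a smooth $B$-scheme $T$, write $H^q(T,K)=\Hom_{\DA(T)}(\Q,K[q])$.

Let $\Gh$ be the \'etale sheaf $G\otimes\Q$. Put
\[
\Hh=\Gh[-1],\qquad S^j=\Sym^j\Hh=(\textstyle\bigwedge^j\Gh)[-j],\qquad
V(T)=G(T)\otimes\Q ,
\]
with $S^j=0$ for $j<0$. We use the following results.
\begin{itemize}
\item[(M1)] $H^q(T,\Q(j))=K_{2j-q}(T)^{(j)}$ \cite[Sections 14.2, 16.2]{CD}. This
group is zero for $j<0$, for $j=0$ and $q\ne0$, and for $j=1$ and $q\le0$. If $T$
is connected, then $H^0(T,\Q)=\Q$ and $H^1(T,\Q(1))=\Oh^*(T)\otimes\Q$ \cite{So}.
\item[(M2)] The object $\Hh$ is compatible with base change and dualizable. Its
dimension is $r=1$ for $\Gm$, and $r=2g$ otherwise. One has
$\bigwedge^r\Hh\cong\Q(g)$ and $\bigwedge^{r+1}\Hh=0$. There is an isomorphism of
algebras $\pi_*\Q\cong\bigoplus_a(\bigwedge^a\Hh^\vee)[-a]$. Under it, the class in
$H^1(G,\Hh)$ of the tautological section $x\in G(G)$ is the coevaluation of $\Hh$
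\cite[Proposition 2.7, Theorem 3.3, Section 4]{AHP}.
\item[(M3)] If $K\in\DA(G)$ is a successive extension of pullbacks from $B$, then
$e^!K\cong e^*K(-g)[-2g]$, naturally in $K$ \cite[Section 2.8]{HK}.
\end{itemize}
By (M2), $H^*(B,\Hh^\vee)$ is a direct summand of the cokernel of
$H^{*+1}(B,\Q)\to H^{*+1}(G,\Q)$. Hence (M1) gives
\begin{equation}\label{neg}
H^*(B,\Q(-1))=0,\qquad H^*(B,\Hh^\vee)=0 .
\end{equation}

\subsection{Twisted complexes}\label{twist}

\begin{Def}
A \emph{coefficient module} is a graded module $N=(N_j)_{j\ge0}$ over the graded
algebra $S=(S^j)_{j\ge0}$, in the category of spectra. We call $j$ the
\emph{weight}.
\end{Def}

An element $s\in V(T)$ is a $1$-cocycle of $\Hh$ over $T$. So it acts on $N|_T$,
raising degree and weight by one. These operators anticommute with $d$ and with
each other. Define
\[
N_s^{(n)}=\Bigl(\,\bigoplus_{j\le n}N_j\,,\ d-s\Bigr),
\]
where $s$ acts by zero on $N_n$. The projections make $(N_s^{(n)})_n$ a projective
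system. For $c\in\Q^*$, multiplication by $c^j$ on $N_j$ is an isomorphism
$\tau_c:N_s^{(n)}\to N_{cs}^{(n)}$.

Next, let $W$ be a finite dimensional vector space with a linear map to $V(T)$,
and let $(v_a)$ be a basis of $W$. Define
\[
N_W^{(n)}=\Bigl(\,\bigoplus_{j\le n}\Sym^{n-j}W\otimes N_j\,,\
d-\sum_a\frac{\partial}{\partial v_a}\otimes v_a\Bigr).
\]
There is an inclusion $\iota:N_n\to N_W^{(n)}$. For $s\in W$ there is a morphism
\[
\iota_s:N_s^{(n)}\longrightarrow N_W^{(n)},\qquad
(y_j)_j\longmapsto\Bigl(\frac{s^{n-j}}{(n-j)!}\otimes y_j\Bigr)_j .
\]
For $N=S$, the complex $M_W=S_W^{(1)}$ is the one-motive $[W\to\Gh]$, up to the
sign of the differential, and $S_W^{(n)}=\Sym^nM_W$. Likewise $S_s^{(n)}$ is the
$n$-th symmetric power of the Kummer complex $M_s=S_s^{(1)}$, written in divided
powers. Thus $(S_x^{(n)})_n$ is the logarithmic pro-sheaf.

\begin{Prop}\label{model}
Let $N$ be a coefficient module. There are weight-graded dg modules
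$A(T)=\bigoplus_jA_j(T)$ over $\bigwedge V(T)$, contravariant in the smooth
$B$-scheme $T$, with the following property. The complexes $A_j(T)$,
$A(T)_s^{(n)}$ and $A(T)_W^{(n)}$, the last two formed as above, compute the
cohomology of $T$ with coefficients in $N_j$, $N_s^{(n)}$ and $N_W^{(n)}$.
\end{Prop}

\begin{Proof}
Graded $S$-modules form a model category whose fibrations and weak equivalences
are those of the underlying spectra (\cite[Theorem 4.1]{SS},
\cite[Section 7.2]{CD}). Choose a fibrant replacement $N\to N'$. Let $A_j(T)$ be
the complex of sections over $T$ of the zeroth term of $N'_j$. It computes
$H^*(T,N_j)$, and the action of $S$ gives the module structure. The twisted
objects have finite filtrations by weight. The other two claims therefore follow
from the five lemma.
\end{Proof}

\begin{Def}
A \emph{ladder} of degree $q$ for $s\in V(T)$ is a sequence of cochains
$\rho_j\in A_j^q(T)$, $j\ge0$, with $d\rho_0=0$ and $d\rho_j=s\rho_{j-1}$ for
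$j\ge1$.
\end{Def}

The truncations of a ladder are cocycles. So a ladder represents an element of
$\varprojlim_nH^q(T,N_s^{(n)})$.

\begin{Lem}\label{ladder}
Every element $p=(p^{(n)})_n$ of this limit is represented by a ladder. The ladder
can be chosen to begin with any given cocycle representing one of the $p^{(n)}$.
\end{Lem}

\begin{Proof}
Let $y$ represent $p^{(n)}$, and let $z$ represent $p^{(n+1)}$. The truncation of
$z$ differs from $y$ by a coboundary. Truncation is surjective on cochains, so we
can change $z$ by a coboundary in such a way that it extends $y$. Now iterate.
\end{Proof}

\subsection{The polylog in motivic cohomology}\label{polylog}

From now on we consider three cases. In each of them we put $i=2g-1$, and we fix a
coefficient module $N$ and an integer $w$.
\begin{itemize}
\item[(cl)] $G=\Gm$, $N_j=S^j\cong\Q(j)$, and $w=1$.
\item[(ell)] $G=\Eh$ is an elliptic curve,
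$N_j=\Cone(S^{j-1}\otimes\Hh\to S^j)[-1]$, and $w=2$.
\item[(ab)] $G$ is an abelian scheme, $N_j=S^j\otimes\Hh^\vee(g)$, and $w=1$. Here
$\Hh^\vee(g)$ is represented by a cofibrant spectrum.
\end{itemize}
In case (ell) we have $\bigwedge^3\Hh=0$. Hence the Koszul sequence
\[
0\longrightarrow S^{j-2}\otimes\textstyle\bigwedge^2\Hh\longrightarrow
S^{j-1}\otimes\Hh\longrightarrow S^j\longrightarrow0
\]
is split exact in $\DA(B)$ for $j\ge1$. It follows that
\begin{equation}\label{Nell}
N_0=\Q[-1],\qquad N_1\cong0,\qquad N_j\cong S^{j-2}(1)\quad(j\ge2).
\end{equation}
The use of this cone reflects the vanishing of the symmetrization of the elliptic
polylogarithm \cite[1.6.11]{W2}. The sign part of the relative cohomology of
$\Eh^{(n)}$ is $S^n(-n)[-n]$ (see \cite[Subsection 3.1]{W2}). So for $k\ge2$,
\begin{equation}\label{geom}
H^1(B,N_k)\cong H^{k-1}_{\Mh}(\Eh^{(k-2)},\Q(k-1))^{\rm sgn}.
\end{equation}

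\begin{Prop}\label{res}
In each of the three cases, the residue along $e$ is an isomorphism
\[
\varprojlim_nH^i(U,N_x^{(n)})\longrightarrow\prod_{j\ge0}H^0(B,N_j(-g)).
\]
\end{Prop}

\begin{Proof}
First consider a module of the form $S\otimes K$, where $H^*(B,K(-g))=0$. By (M2),
multiplication by $x$ on
\[
H^*(G,S^j\otimes K)=\bigoplus_aH^{*-a}(B,\textstyle\bigwedge^a\Hh^\vee\otimes
S^j\otimes K)
\]
is induced by the Koszul differential. The anticommutator of this differential
with contraction is the scalar $r-a+j$ on $\bigwedge^a\Hh^\vee\otimes S^j$. The
scalar vanishes only for $(a,j)=(r,0)$, and that term has no cohomology by
assumption. Hence
\[
0\longrightarrow H^*(G,K)\xrightarrow{\ x\ }H^{*+1}(G,S^1\otimes K)
\xrightarrow{\ x\ }H^{*+2}(G,S^2\otimes K)\xrightarrow{\ x\ }\cdots
\]
is exact.

Let $(y_0,\dots,y_{n+1})$ be a cocycle on $G$ for $(S\otimes K)_x^{(n+1)}$. Suppose
that its first non-zero component is $y_j$, with $j\le n$. Then $dy_j=0$ and
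$xy_j=dy_{j+1}$. By exactness, $y_j=xu+du'$, where $u$ is a cocycle of weight
$j-1$. Subtracting $(d-x)(u'-u)$ removes $y_j$ and does not change the lower
components. Therefore the transition maps of $H^*(G,(S\otimes K)_x^{(n)})$ are
zero.

By (\ref{neg}), this applies to (cl) and (ab). In case (ell) it applies to $K=\Q$
and to $K=\Hh$, because $\Hh(-1)\cong\Hh^\vee$. Up to shifts, $N$ is an extension
of these two modules. So in all cases, the system $H^*(G,N_x^{(n)})$ is pro-zero.

Finally, $e^*N_x^{(n)}=\bigoplus_{j\le n}N_j$. By (M3), the localization sequence
reads
\[
H^i(G,N_x^{(n)})\to H^i(U,N_x^{(n)})\to\bigoplus_{j\le n}H^0(B,N_j(-g))
\to H^{i+1}(G,N_x^{(n)}).
\]
Its middle arrow is thus an isomorphism of pro-objects.
\end{Proof}

\begin{Def}
The \emph{polylogarithm} $\pol=(\pol^{(n)})_n$ is the element of
$\varprojlim_n H^i(U,N_x^{(n)})$ whose residue is concentrated in weight $w$, where
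it is
\begin{itemize}
\item[{\rm(cl)}] the element $1\in H^0(B,\Q)$;
\item[{\rm(ell)}] the element of $H^0(B,\Q)$ for which
$\pol^{(0)}=1\in H^0(U,\Q)$;
\item[{\rm(ab)}] the identity of $\Hh$.
\end{itemize}
\end{Def}

The normalization in case (ell) is possible. Indeed, if $p^{(0)}=0$, then by
(\ref{Nell}) the class $p^{(2)}$ comes from
$H^1(U,\Q(1))=\Oh^*(B)\otimes\Q$, and so it has no residue. By its definition,
$\pol$ is compatible with base change.

\begin{Lem}\label{first}
In case {\rm(cl)}, the class $\pol^{(1)}$ is represented by $(0,(1-x)\cdot\mathbf1)$,
where $\mathbf1\in A_0^0(U)$ is the unit.
\end{Lem}

\begin{Proof}
Since $H^1(U,\Q)=0$, the class comes from an element $u$ of $\Oh^*(U)\otimes\Q$ of
order one along $e$. The unit $x$ maps to zero in $H^1(U,N_x^{(1)})$. So we may
take $u=c(1-x)$, with $c\in\Oh^*(B)\otimes\Q$. The class lifts to $N_x^{(2)}$, hence
$x\cup u=0$. The Steinberg relation gives $x\cup c=0$. Taking the residue at $x=0$,
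we see that $c$ is trivial.
\end{Proof}

\begin{Prop}\label{norm}
Let $m$ be an integer which is invertible on $B$. Let $s\in U(B)$ be such that
$[m]^{-1}(s)$ is a disjoint union of sections. Then
\[
\sum_{[m]t=s}\tau_m(t^*\pol)=m^w\,s^*\pol .
\]
\end{Prop}

\begin{Proof}
The map $[m]:G-G[m]\to U$ is finite \'etale, and $[m]^*N_x^{(n)}=N_{mx}^{(n)}$.
Restrict $\tau_m\pol$ to $G-G[m]$ and take its trace. The residue of the trace is
the trace of the residues along $G[m]$. Only $e$ contributes, and we obtain $m^w$
times the residue of $\pol$. By Proposition~\ref{res}, the trace equals $m^w\pol$.
Now pull back along $s$.
\end{Proof}

\section{The formalism of Bloch groups}\label{II}

We define the complexes in Subsection~\ref{complexes}, and state the results in
Subsection~\ref{results}. The proofs of \ref{main}, \ref{formula}, \ref{reg} and
\ref{choice} are postponed to Section~\ref{III}.

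\subsection{Polylogarithmic complexes}\label{complexes}

In order to admit divisors whose points are not rational over $B$, we fix a
connected Galois covering $\bB\to B$ with profinite group $\Pi$. It is a limit of
finite \'etale Galois coverings $B_\alpha$. Two examples are $\bB=B$, and the
separable closure of a field. Cohomology of $\bB$ means the direct limit over the
$B_\alpha$. Its $\Pi$-invariants are the cohomology of $B$. Put
\[
V=G(\bB)\otimes\Q,\qquad \Lambda=\textstyle\bigwedge V,\qquad
A=\varinjlim A(B_\alpha).
\]
The elements of $V$ have degree and weight one. The group $\Pi$ acts discretely on
these objects.

Let $L_j$ be the vector space with basis $[s]_j$, $s\in U(\bB)$. We place it in
degree $i$ and weight $j$. In cases (ell) and (ab), take $j\ge0$ and put
\[
\widetilde\Ch=\Lambda\otimes L,\qquad \delta[s]_0=0,\qquad
\delta[s]_j=s\otimes[s]_{j-1}\quad(j\ge1).
\]
In case (cl), take $j\ge2$ and put
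\[
\widetilde\Ch=\Lambda\oplus(\Lambda\otimes L),\qquad \delta[s]_2=s\wedge(1-s),\qquad
\delta[s]_j=s\otimes[s]_{j-1}\quad(j\ge3).
\]
We extend $\delta$ so that $\widetilde\Ch$ becomes a dg $\Lambda$-module; it is
zero on the summand $\Lambda$.

\begin{Def}
A \emph{system of Bloch groups} is a family of quotients $\Bl_j=L_j/R_j$ by
$\Pi$-stable subspaces such that $\delta R_j\subset V\otimes R_{j-1}$. (We put
$R_j=0$ where $L_j$ is not defined.) The image of $[s]_j$ is denoted by
$\{s\}_j$. The \emph{polylogarithmic complex} $\Ch_k$ is the part of weight $k$ of
$\Ch=\widetilde\Ch/(\Lambda\otimes R)$.
\end{Def}

Thus $\Ch_k$ starts in degree $i$, and has the shape
\[
\Bl_k\longrightarrow V\otimes\Bl_{k-1}\longrightarrow
\textstyle\bigwedge^2V\otimes\Bl_{k-2}\longrightarrow\cdots .
\]
In case (cl) we always assume $k\ge2$. The complex then ends with
$\bigwedge^{k-2}V\otimes\Bl_2\to\bigwedge^kV$.

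\subsection{Statement of the main results}\label{results}

\begin{MainThm}\label{main}
In each of the cases {\rm(cl)}, {\rm(ell)} and {\rm(ab)}, there exist a system of
Bloch groups and a $\Pi$-equivariant morphism of weight-graded dg
$\Lambda$-modules $\varphi:\Ch\to A$ with the following properties.
\begin{itemize}
\item[(a)] For every $k$, the induced map
\[
\Eis_k:\ker(\delta\,|\Bl_k)=H^i(\Ch_k)\longrightarrow H^i(\bB,N_k)
\]
is injective.
\item[(b)] For every $s\in U(\bB)$, the ladder $(\varphi\{s\}_j)_j$ represents
$s^*\pol$. In case {\rm(cl)}, its first two terms are understood to be $0$ and
$(1-s)\cdot\mathbf1$.
\item[(c)] The distribution relation
\[
\{s\}_k=m^{k-w}\sum_{[m]t=s}\{t\}_k
\]
holds in $\Bl_k$ whenever the integer $m$ is invertible on $B$ and $[m]^{-1}(s)$
splits over $\bB$.
\end{itemize}
\end{MainThm}

We call $\Eis_k$ the \emph{Eisenstein symbol}. It sends $\Pi$-invariant elements to
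classes on $B$. Its relation to the polylogarithm is as follows.

\begin{Prop}\label{formula}
Let $D=\sum\lambda_s\{s\}_k$ lie in the kernel of $\delta$. Let $W\subset V$ be a
finite dimensional subspace containing the $s$ which occur, and in case
{\rm(cl)} also the $1-s$. Then
\[
\iota(\Eis_kD)=\sum\lambda_s\,\iota_s(s^*\pol^{(k)})\qquad
\text{in } H^i(\bB,N_W^{(k)}).
\]
\end{Prop}

To state the regulator formulae, recall two functions. The single valued
polylogarithm of \cite{Z} is
\[
P_k(z)=\sum_{j=0}^{k-1}\frac{2^jB_j}{j!}\log^j|z|\,{\rm Li}_{k-j}(z)\ \in\
\C/\R(k),
\]
where the $B_j$ are the Bernoulli numbers. For a complex elliptic curve
$E=\C/\Gamma$, the Eisenstein--Kronecker series of \cite[1.2.8]{W2} is
\[
G_{E,k}(s)=\frac{{\rm covol}(\Gamma)}{2\pi}\sum_{\alpha+\beta=k-2}
(dz)^\alpha(d\bar z)^\beta\sum_{\gamma\in\Gamma-\{0\}}
\frac{\langle s,\gamma\rangle}{\gamma^{\alpha+1}\bar\gamma^{\beta+1}} ,
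\]
where $\langle\ ,\ \rangle$ is the Pontryagin pairing. It takes values in
$\Sym^{k-2}H^1(E,2\pi\sqrt{-1}\,\R)$.

\begin{Thm}\label{reg}
In cases {\rm(cl)} and {\rm(ell)}, let $b$ be a complex point of $\bB$, and let
$r_b$ be the regulator to the real absolute Hodge cohomology of the fibre at $b$.
If $k\ge2$ and $\delta D=0$, where $D=\sum\lambda_s\{s\}_k$, then
\[
r_b(\Eis_kD)=c_k\sum\lambda_sP_k(s_b),\qquad\text{respectively}\qquad
r_b(\Eis_kD)=c'_k\sum\lambda_sG_{\Eh_b,k}(s_b).
\]
The constants $c_k,c'_k\in\Q^*$ depend only on $k$.
\end{Thm}

Let us spell out the three cases.

\begin{Cor}\label{ell}
For every elliptic curve $\Eh$ over $B$, the data {\rm(a)--(c)} of the introduction
exist in all weights. For $k\ge2$, the Eisenstein symbol is the case $q=1$ of maps
\[
H^q(\Ch_k)^\Pi\longrightarrow H^{k+q-2}_{\Mh}(\Eh^{(k-2)},\Q(k-1))^{\rm sgn},
\]
which are compatible with cup product by sections of $\Eh$.
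\end{Cor}

\begin{Proof}
Combine \ref{main}, \ref{reg}, (\ref{Nell}) and (\ref{geom}).
\end{Proof}

\begin{Rem}
{\rm The low weights are as expected. Suppose that $U(\bB)$ is not empty. Since
$\pol^{(0)}=1$, property \ref{main}\,(a) shows that $\Bl_0=\Q$, with $\{s\}_0=1$.
Since $N_1\cong0$, it also shows that $\delta$ embeds $\Bl_1$ into $V$, with
$\{s\}_1\mapsto s$. So the differential is
$\{s\}_k\mapsto\{s\}_1\otimes\{s\}_{k-1}$, as in \cite{W2}.}
\end{Rem}

\begin{Cor}\label{cl}
Let $F$ be any field, and write $F^*_\Q=F^*\otimes\Q$. There are quotients $\Bl_k$
of $\Q[F-\{0,1\}]$, for $k\ge2$, and maps from the cohomology of
\[
\Bl_k\longrightarrow F_\Q^*\otimes\Bl_{k-1}\longrightarrow\cdots\longrightarrow
\textstyle\bigwedge^{k-2}F_\Q^*\otimes\Bl_2\longrightarrow\bigwedge^kF_\Q^*
\]
in degree $q$ to $K_{2k-q}(F)^{(k)}$, for $1\le q\le k$. They are compatible with
multiplication by $F^*$. For $q=1$ the map is injective, and its regulator at each
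complex embedding is $c_kP_k$. For $q=k$ it is the symbol map on Milnor $K$-theory.
\end{Cor}

\begin{Proof}
Take $B=\bB={\rm Spec}\,F$ in \ref{main} and \ref{reg}. The last assertion holds
because $\varphi$ sends $1\in\Lambda$ to $\mathbf1$; see
Subsection~\ref{proofmain}.
\end{Proof}

\begin{Cor}\label{ab}
For every abelian scheme of relative dimension $g$ over $B$, there are Bloch groups
and injective maps
\[
\Eis_k:\ker(\delta\,|\Bl_k)^\Pi\longrightarrow
H^{2g-1}(B,\Sym^k\Hh\otimes\Hh^\vee(g)).
\]
On a torsion section $s$, this is the component of weight $k$ of $s^*\pol$.
\end{Cor}

\begin{Proof}
This is \ref{main}\,(a) and (b). For torsion $s$, the complex $N_s^{(k)}$ is the
direct sum of the $N_j$ with $j\le k$.
\end{Proof}

The vanishing conjectures are not needed for existence, but they do imply
uniqueness.

\begin{Prop}\label{choice}
Let $f:\bB'\to\bB$ cover a morphism of bases $B'\to B$. Suppose that
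$H^{i-1}(\bB',N_j)=0$ for $j<k$; in case {\rm(cl)}, only for $1\le j<k$. Make
arbitrary choices in \ref{main} on both bases. Then for $j\le k$, the rule
$\{s\}_j\mapsto\{f^*s\}_j$ defines a map of Bloch groups, and this map commutes with
$\Eis_j$.
\end{Prop}

Take $f={\rm id}$. Then the groups $\Bl_k$ and the symbols $\Eis_k$ are independent
of all choices for $k\le3$ in case (ell), and for $k=2$ in case (cl). They are so
for all $k$ if the respective Beilinson--Soul\'e conjecture holds.

\section{The proofs}\label{III}

Subsection~\ref{quot} contains the argument that replaces the vanishing
conjectures. We apply it in Subsection~\ref{proofmain}. The last two subsections
deal with the dependence on choices and with the regulators.

\subsection{Quotient complexes}\label{quot}

In the following statement, all objects are weight-graded and carry a discrete
action of $\Pi$. Maps preserve the weight and are equivariant. We shall use that
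discrete $\Q[\Pi]$-modules are semisimple.

\begin{Prop}\label{key}
Let $X=X'\oplus(\Lambda\otimes L)$ be a dg $\Lambda$-module with differential
$\delta$. Here $X'$ is a dg submodule, and $L=\bigoplus_{j\ge0}L_j$ is concentrated
in degree $i$. Let $\rho:X\to A$ be a morphism of dg $\Lambda$-modules. Then there
exist $\Pi$-stable subspaces $R_j\subset L_j$, and a $\Lambda$-linear map
$h:X\to A$ of degree $-1$ which is zero on $X'$, such that
$\varphi=\rho-dh-h\delta$ has the following properties.
\begin{itemize}
\item[(a)] $R_j$ is contained in
$Z_j=\{l\in L_j\mid\delta l\in V\otimes R_{j-1}\}$.
\item[(b)] $\varphi$ vanishes on $\Lambda\otimes R$.
\item[(c)] The map $Z_j\to H^i(A_j)$ induced by $\varphi$ has kernel $R_j$.
\end{itemize}
\end{Prop}

\begin{Proof}
Linearity of $h$ means that $h(a\otimes l)=(-1)^{\deg a}a\,h(l)$. So $h$ is
determined by its values on $L$, and these can be prescribed freely. For reasons of
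degree and weight, $\delta L_j\subset X'\oplus(V\otimes L_{j-1})$. Hence
$X_{<j}=X'\oplus(\Lambda\otimes L_{<j})$ is a dg submodule, and it contains
$\delta L_j$.

We use induction on $j$, starting with $R_{-1}=0$. Suppose that $R$ and $h$ have
been defined on $L_{<j}$. Then $h$ and $\varphi$ are defined on $X_{<j}$. For
$l\in L_j$, put
\[
\psi(l)=\rho(l)-h(\delta l)\in A_j^i .
\]
Since $\delta^2=0$, we have
\[
d\psi(l)=\rho(\delta l)-dh(\delta l)=\varphi(\delta l).
\]
If $l\in Z_j$, then the right hand side is zero, because $\varphi$ is
$\Lambda$-linear and vanishes on $R_{j-1}$. Thus $\psi$ induces a map
$Z_j\to H^i(A_j)$. Define $R_j$ to be its kernel.

Now $\psi$ maps $R_j$ into $dA_j^{i-1}$. By semisimplicity, there is an equivariant
linear map $h:R_j\to A_j^{i-1}$ with $dh=\psi$. Extend it by zero on a $\Pi$-stable
complement of $R_j$ in $L_j$. On $L_j$ we then have $\varphi=\psi-dh$. This map
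vanishes on $R_j$, and on $Z_j$ it induces the same map to cohomology as $\psi$.
So (a)--(c) hold in weight $j$.
\end{Proof}

\subsection{Proof of the Main Theorem}\label{proofmain}

\begin{Proof}[Proof of Main Theorem~\ref{main}]
We proceed in three steps.

\emph{Step 1.} By Lemma~\ref{ladder}, we can represent $\pol$ by a ladder
$\rho_j\in A_j^i(U)$. In case (cl), we let it begin with $0$ and
$(1-x)\cdot\mathbf1$, using Lemma~\ref{first}. A section $s\in U(\bB)$ is a
morphism of smooth $B$-schemes $B_\alpha\to U$. So we may define
\[
\rho[s]_j=s^*\rho_j\in A_j^i ,
\]
and in case (cl) also $\rho(1)=\mathbf1$. By the ladder equations, this extends to
a morphism of dg $\Lambda$-modules $\rho:\widetilde\Ch\to A$. It is
$\Pi$-equivariant, because $A(T)$ is functorial in $T$.

\emph{Step 2.} We impose the distribution relations for non-torsion sections. Let
$\ell\subset V$ be a line. Let $X_\ell$ be the vector space with basis the sections
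$(s)$, $s\in U(\bB)$, whose image in $V$ spans $\ell$. Let $Y_\ell\subset X_\ell$ be
spanned by the elements
\[
(s)-m^{-w}\sum_{[m]t=s}(t),
\]
for $s$ and $m$ as in \ref{main}\,(c). Choose a projector $p_\ell$ of $X_\ell$ with
kernel $Y_\ell$. We can do so equivariantly for the stabilizer of $\ell$, which is
open in $\Pi$. By transport along orbits, the whole family $(p_\ell)$ is then
$\Pi$-equivariant.

Choose a generator $v$ of $\ell$, and write $s=a_sv$ in $V$. Embed $X_\ell$ into
$L_j$ by
\[
y\longmapsto y_j,\qquad (s)_j=a_s^{-j}[s]_j .
\]
Then $\delta y_j=v\otimes y_{j-1}$ above the lowest weight. A change of $v$
multiplies this embedding by a scalar. So the $p_\ell$, together with the identity
on torsion sections, define an equivariant projector $p$ of $L_j$ which does not
depend on the generators. Its kernel $Y_j$ is spanned by the distribution relations
of weight $j$ for non-torsion sections.

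In cases (ell) and (ab), $p$ commutes with $\delta$. By Proposition~\ref{norm}, for
$y\in Y_\ell$ the sequence $(\rho(y_j))_j$ is a ladder for $v$ which represents zero.

In case (cl), we also have to consider weight one. For $m>0$ we have
$1-s=\prod_{t^m=s}(1-t)$. For $m<0$ the same holds in $V$ modulo $\ell$. Hence the
full ladder attached to $y\in Y_\ell$ begins with $0$ and $av\cdot\mathbf1$, for some
$a\in\Q$. It follows that $\delta y_2=a\,v\wedge v=0$. So $p$, extended by the
identity on $\Lambda$, again commutes with $\delta$. Moreover, the ladder
$(0,av\cdot\mathbf1,0,\dots)$ is the coboundary of $-a\mathbf1$. So
Proposition~\ref{norm} shows that $(0,0,\rho(y_2),\rho(y_3),\dots)$ represents zero.

In all cases, $\rho\circ p$ is therefore a morphism of dg $\Lambda$-modules
\[
\rho':\widetilde\Ch/(\Lambda\otimes Y)\longrightarrow A .
\]
Taking $v=s$ and $y=(s)-p_\ell(s)$, we see that $(\rho'[s]_j)_j$ still represents
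$s^*\pol$.

\emph{Step 3.} Apply Proposition~\ref{key} to $\rho'$. Take $X'=\Lambda$ in case
(cl), and $X'=0$ otherwise. Let $\Bl_j$ be the resulting quotient of $L_j/Y_j$. By
\ref{key}\,(a) and (b), this is a system of Bloch groups, and $\varphi$ is a morphism
$\Ch\to A$. Property \ref{main}\,(a) is \ref{key}\,(c). Furthermore,
\[
\varphi\{s\}_j=\rho'[s]_j-\bigl(dh[s]_j-s\,h[s]_{j-1}\bigr),
\]
where $h[s]_j$ is read as zero if $L_j$ is not defined. So the ladders given by
$\varphi$ and by $\rho'$ differ by the image of $(h[s]_j)_j$ under $d-s$. This proves
\ref{main}\,(b).

For non-torsion $s$, property \ref{main}\,(c) holds by Step~2. For torsion $s$, both
sides of the relation lie in the kernel of $\delta$. They have the same image under
$\Eis_k$, by \ref{main}\,(b) and Proposition~\ref{norm}. By \ref{main}\,(a), they are
equal.
\end{Proof}

\begin{Proof}[Proof of Proposition~\ref{formula}]
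By \ref{main}\,(b), the right hand side is represented by the cocycle with components
\[
z_j=\frac1{(k-j)!}\sum_s\lambda_s\,s^{k-j}\otimes\varphi\{s\}_j,\qquad 0\le j\le k .
\]
The component $z_k=\varphi(D)$ represents $\Eis_kD$. Apply $\delta$ repeatedly to the
last factor of the equation $\delta D=0$. We obtain
$\sum\lambda_s\,s^{\otimes(k-j)}\otimes\{s\}_j=0$ for all $j<k$ for which $\Bl_j$ is
defined. Hence $z_j=0$ for these $j$. This settles cases (ell) and (ab).

In case (cl), we have $z_0=0$, and there remains the term
\[
z_1=\frac1{(k-1)!}\sum\lambda_s\,s^{k-1}\otimes(1-s)\ \in\ \Sym^{k-1}W\otimes W .
\]
One more application of $\delta$ gives
$\sum\lambda_s\,s^{k-2}\otimes s\wedge(1-s)=0$. So $z_1$ is closed, when viewed as a
polynomial one-form. By the Poincar\'e lemma,
$z_1=\sum_a\partial\Phi/\partial v_a\otimes v_a$ for some $\Phi\in\Sym^kW$. This is the
coboundary of $-\Phi\otimes\mathbf1$.
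\end{Proof}

\subsection{Dependence on the choices}

\begin{Proof}[Proof of Proposition~\ref{choice}]
Let $W'$ be a finite dimensional subspace of $G(\bB')\otimes\Q$. We claim that
\[
\iota:H^i(\bB',N_j)\longrightarrow H^i(\bB',N_{W'}^{(j)})
\]
is injective for $j\le k$ (with $j\ge2$ in case (cl)). It suffices to show that
$H^{i-1}$ of the quotient $N_{W'}^{(j)}/N_j$ vanishes. The graded pieces of this
quotient are $\Sym^{j-a}W'\otimes N_a$, for $a<j$. So the claim is clear in cases
(ell) and (ab). In case (cl), the group in question embeds into the kernel of the
derivative
\[
\Sym^jW'\longrightarrow\Sym^{j-1}W'\otimes H^1(\bB',\Q(1)),
\]
and this kernel is zero by (M1).

We now use induction on $j$. Suppose that the map of Bloch groups is defined in
weight $j-1$. Let $l\in L_j$ be such that its image $D\in\Bl_j$ satisfies
$\delta D=0$. Then $f^*l$ defines an element $D'$ of the kernel of $\delta$ over
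$\bB'$. The polylogarithm is compatible with base change. So
Proposition~\ref{formula} gives $\iota(\Eis_jD')=\iota(f^*\Eis_jD)$ for $W'$ large
enough. By the claim, $\Eis_jD'=f^*\Eis_jD$. If $l\in R_j$, then this class is zero,
and $D'=0$ by \ref{main}\,(a). Hence the map is defined in weight $j$.
\end{Proof}

\subsection{The Eisenstein symbol in absolute Hodge cohomology}

We use the Hodge realization on schemes of finite type over $\C$. It is a tensor
functor from constructible motives to the derived category of mixed Hodge modules,
and it commutes with the six operations \cite{T}.

\medskip

\begin{Proof}[Proof of Theorem~\ref{reg}]
Pull back the identity of Proposition~\ref{formula} to $b$, and pass to real mixed
Hodge structures. In each case we construct a left inverse of $\iota$ on
$\Ext^1$, and evaluate it on the polylogarithm.

\emph{Case} (ell). The realization of $(S_x^{(n)})_n$ is the logarithmic pro-sheaf.
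The identifications of its graded pieces with symmetric powers agree with those of
\cite[Subsection 1.2]{W2}, up to non-zero rational factors which depend only on the
weight \cite[1.5.5, 1.5.7]{W2}.

Consider the image of $\pol$ under the projections
$N_x^{(n)}\to S_x^{(n-1)}\otimes\Hh$. For $n=1$, this projection is the boundary map
$\Q[-1]\to\Hh$ of the Kummer extension. Since $\pol^{(0)}=1$, the first component of
the image is $\pm x$. Now the Hodge theoretic polylogarithm is the unique compatible
system whose first component is the Abel--Jacobi class of the tautological section
\cite[1.5.8]{W2}. So our system realizes to it, up to sign, under
$\Hh\cong\Hh^\vee(1)$.

The real Hodge structure $M_W$ has weights $0$ and $-1$. Hence there is a unique
retraction $M_W\to\Hh$. It restricts to the unique retraction of each $M_s$.
Consider the composition
\[
N_W^{(k)}\longrightarrow\Sym^{k-1}M_W\otimes\Hh\longrightarrow
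S^{k-1}\otimes\Hh\longrightarrow S^{k-2}(1),
\]
where the last arrow is contraction, scaled so as to split the Koszul sequence. This
is a left inverse of $\iota$. By the preceding paragraph, it maps
$\iota_s(s^*\pol^{(k)})$ to the class denoted by $s_b^*\pol_k$ in
\cite[Subsection 1.2]{W2}, times a non-zero rational number which depends only on
$k$. That class equals $G_{\Eh_b,k}(s_b)$ (\cite[3.3--3.6]{BL}, \cite[1.2.9]{W2}).

\emph{Case} (cl). The realization of $\pol$ is determined by its residue. Indeed, the
proof of Proposition~\ref{res} shows that the system $H^1(\Gm,S_x^{(n)})$ is pro-zero
in absolute Hodge cohomology as well, since $\Hom(\Q,\Q(-1))=0$. Up to signs, the
realization is therefore the push-out of the classical polylogarithmic extension
(\cite{BD}, \cite{HW}) along the inclusions $S_x^{(n-1)}(1)\to S_x^{(n)}$.

We recall two facts from \cite[Sections 1 and 2]{BD}. First, a real mixed Tate Hodge
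structure amounts to a graded real vector space with operators $\sigma_m$ of degree
$m$, for $m\ge1$. These act on tensor products as derivations, and $\sigma_k$
identifies $\Ext^1(\R,\R(k))$ with $\C/\R(k)$. Second, on the polylogarithmic Hodge
structure at $z$, the coefficient of $\sigma_k$ between $\R(0)$ and $\R(k)$ is
$P_k(z)$, up to a non-zero rational factor which depends only on $k$.

On $M_W$, the $\sigma_m$ with $m\ge2$ vanish for reasons of degree. So they vanish on
$\Sym^kM_W$. Given an extension of $\R$ by $\Sym^kM_W$, lift $1$ to a vector of degree
zero and apply $\sigma_k$. The result lies in the graded piece $\R(k)$. Since
$k\ge2$, it does not depend on the lift. This defines a left inverse of $\iota$ on
$\Ext^1$. By the second fact, its value on $\iota_s(s^*\pol^{(k)})$ is $c_kP_k(s_b)$.
\end{Proof}

\begin{thebibliography}{AHP}

\bibitem[AHP]{AHP} G.~Ancona, A.~Huber, S.~Pepin Lehalleur, \emph{On the relative
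motive of a commutative group scheme}, Algebr.\ Geom.~3 (2016); arXiv:1409.3401.

\bibitem[Be]{Be} A.~Beilinson, \emph{Higher regulators of modular curves},
Contemp.\ Math.~55, Part I (1986).

\bibitem[BD]{BD} A.~Beilinson, P.~Deligne, \emph{Interpr\'etation motivique de la
conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, Proc.\ Sympos.\ Pure
Math.~55, Part 2 (1994).

\bibitem[BL]{BL} A.~Beilinson, A.~Levin, \emph{The elliptic polylogarithm},
Proc.\ Sympos.\ Pure Math.~55, Part 2 (1994).

\bibitem[BK]{BK} S.~Bloch, I.~K\v r\'\i\v z, \emph{Mixed Tate motives}, Ann.\ of
Math.~140 (1994).

\bibitem[Bo]{Bo} V.~Bolbachan, \emph{On Goncharov's conjecture in next to Milnor
degree}, arXiv:2404.06271.

\bibitem[CD]{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed
motives}, Springer, 2019.

\bibitem[G]{G} A.~Goncharov, \emph{Geometry of configurations, polylogarithms, and
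motivic cohomology}, Adv.\ Math.~114 (1995).

\bibitem[GL]{GL} A.~Goncharov, A.~Levin, \emph{Zagier's conjecture on $L(E,2)$},
Invent.\ Math.~132 (1998).

\bibitem[HK]{HK} A.~Huber, G.~Kings, \emph{Polylogarithm for families of commutative
group schemes}, J.\ Algebraic Geom.~27 (2018); arXiv:1505.04574.

\bibitem[HW]{HW} A.~Huber, J.~Wildeshaus, \emph{Classical motivic polylogarithm
according to Beilinson and Deligne}, Doc.\ Math.~3 (1998).

\bibitem[J]{J} R.~de Jeu, \emph{Zagier's conjecture and wedge complexes in algebraic
$K$-theory}, Compositio Math.~96 (1995).

\bibitem[K]{K} K.~Kimura, \emph{On a relation of a conjecture of Goncharov to the
co-Lie algebra of Bloch--Kriz mixed Tate motives}, arXiv:2604.17671.

\bibitem[Ki]{Ki} G.~Kings, \emph{$K$-theory elements for the polylogarithm of abelian
schemes}, J.\ reine angew.\ Math.~517 (1999).

\bibitem[KRS]{KRS} A.~Kupers, D.~Rudenko, I.~Sierra, \emph{Mixed Tate motives over
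number fields}, arXiv:2608.26392.

\bibitem[SS]{SS} S.~Schwede, B.~Shipley, \emph{Algebras and modules in monoidal model
categories}, Proc.\ London Math.\ Soc.~80 (2000).

\bibitem[So]{So} C.~Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique},
Canad.\ J.\ Math.~37 (1985).

\bibitem[T]{T} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky
motives}, arXiv:2309.11999.

\bibitem[W1]{W1} J.~Wildeshaus, \emph{On an elliptic analogue of Zagier's
conjecture}, Duke Math.\ J.~87 (1997).

\bibitem[W2]{W2} J.~Wildeshaus, \emph{On the Eisenstein symbol}, arXiv:math/0006170.

\bibitem[Z]{Z} D.~Zagier, \emph{Polylogarithms, Dedekind zeta functions, and the
algebraic $K$-theory of fields}, Progr.\ Math.~89 (1991).

\end{thebibliography}

\end{document}
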